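\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\m}{\mathcal M}

\begin{document}

\title{Markov coding of hyperbolic measures of $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sun and Tian proved that a hyperbolic measure of a $C^1$ diffeomorphism is approximated by horseshoes when its Oseledec splitting is dominated. Cao, Mi and Zou later replaced domination by a continuous invariant splitting near the support. We strengthen the conclusion and weaken the hypothesis. If the stable and unstable Oseledec spaces are separated almost everywhere by closed invariant cone fields, which need not be continuous or strictly invariant, then the measure itself is a bounded-to-one H\"older factor of a measure on a countable Markov shift.

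It follows that a H\"older potential has at most countably many ergodic equilibrium states of this kind, each Bernoulli up to a period, and that a maximal entropy measure of this kind forces a lower bound $ce^{nh_{top}}$ for the number of periodic points along the multiples of a period. For a class of $C^1$ systems which includes all surface diffeomorphisms with a dominated splitting and positive entropy, the ergodic measures of maximal entropy are finite in number and exponentially mixing up to a period.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For $C^{1+\alpha}$ diffeomorphisms there are two levels of description of a hyperbolic measure. Katok \cite{Ka} showed that it is approximated by periodic orbits and horseshoes. Sarig \cite{Sa13} on surfaces, and Ben Ovadia \cite{BO} in all dimensions, showed that it is a finite-to-one factor of a measure on a countable Markov shift. The second description is the source of the results on countability, uniqueness and mixing of equilibrium states in \cite{Sa11,Sa13,BCS1,BCS2}.

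For $C^1$ diffeomorphisms even the stable manifold theorem fails \cite{Pu,BCSh}, and one adds a hypothesis on the splitting. Under domination, stable manifolds were constructed in \cite{ABC}. Sun and Tian \cite{ST} built Liao--Pesin blocks and obtained shadowing, periodic orbits and approximation by horseshoes; see also Gelfert \cite{Ge} and Wang, Zou and Cao \cite{WZC}. Recently Cao, Mi and Zou \cite{CMZ} obtained such results without domination, assuming a continuous invariant splitting on a neighborhood of the support.

These $C^1$ theorems belong to the first level. A horseshoe loses some entropy and in general has zero measure, so it says little about the ergodic properties of the measure it approximates. This leads to the following question.

\medskip
{\bf Can a hyperbolic measure of a $C^1$ diffeomorphism be coded exactly by a Markov shift?}
\medskip

We answer it positively for \emph{cone-hyperbolic} measures (Definition \ref{def:cone}). This class contains the ergodic hyperbolic measures treated in the papers just cited, and also measures whose support carries no invariant splitting. To our knowledge the coding is new already in the dominated case. The results are:
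\begin{enumerate}
\item a bounded-to-one H\"older coding of a whole weak$^*$ neighborhood of the measure, which implies the approximation by horseshoes;
\item countability, uniqueness and the Bernoulli property for equilibrium states, and a lower bound for periodic points without exponential loss;
\item finiteness and exponential mixing of maximal entropy measures for certain systems with a global dominated splitting.
\end{enumerate}
Earlier finiteness theorems for partially hyperbolic systems \cite{MP,MPP} rest on the $C^{1+\alpha}$ coding. The specification method gives uniqueness for some such systems when a strong foliation is minimal \cite[Theorem 9.1]{CT}; we assume no minimality.

Sarig's construction compares two codings of one orbit by means of the H\"older continuity of $Df$, so a different argument is needed. We measure hyperbolicity only by the frequency of visits to an open set, in the spirit of Pliss times and of the good orbit segments of \cite{CT}. As in \cite{CMZ}, derivatives are estimated along true orbits only. This gives a shadowing lemma and a highly redundant coding. We then remove the redundancy by keeping only lexicographically minimal codes, and show that minimality can be tested with finite memory.

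Several tools are borrowed. The cone fields are modelled on those of Wojtkowski \cite{Wo}. Orbit segments are parametrized by the implicit representation of \cite{PY}. The selection of minimal words and the subset construction come from automata theory (see \cite{Ei}), and the bound on fibers is Bowen's diamond argument \cite{Bo}. The passage from a coding to thermodynamic statements follows \cite{Sa11,Sa13,BCS1,BCS2}.

\section{Preliminaries}

Throughout, $M$ is a closed connected Riemannian manifold and $f\in\Diff^1(M)$. The space $\m_f(M)$ of invariant probability measures has the weak$^*$ topology. A measure is \emph{hyperbolic} if almost everywhere no Lyapunov exponent is zero, and \emph{$\chi$-hyperbolic} if almost everywhere no exponent lies in $[-\chi,\chi]$. We write $E^s\oplus E^u$ for its Oseledec splitting into negative and positive exponents. A \emph{horseshoe} is an infinite, transitive, totally disconnected, locally maximal hyperbolic set.

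Put $m(A)=\|A^{-1}\|^{-1}$. An invariant splitting $E\oplus F$ is \emph{dominated} if $\|Df^n|_{E(x)}\|/m(Df^n|_{F(x)})$ tends to zero uniformly in $x$. An invariant bundle $E$ is \emph{quasi-conformal} if $\frac1n\log\big(\|Df^n|_{E(x)}\|/m(Df^n|_{E(x)})\big)$ tends to zero uniformly. Line bundles are quasi-conformal.

\subsection{Cone-hyperbolic Measures}

\begin{Def}\label{def:cone}
Let $U\subseteq M$ be open and let $s,u\ge1$ with $s+u=\dim M$. A \emph{cone pair on $U$} consists of two relatively closed sets $\cC^s,\cC^u\subseteq T_UM$, invariant under multiplication by real numbers, such that:
\begin{enumerate}
\item[(a)] for $x\in U$, the fibers $\cC^s(x)$ and $\cC^u(x)$ contain subspaces of dimensions $s$ and $u$ respectively;
\item[(b)] if $x,fx\in U$, then $Df\,\cC^u(x)\subseteq\cC^u(fx)$ and $Df^{-1}\cC^s(fx)\subseteq\cC^s(x)$.
\end{enumerate}
The pair \emph{separates} a hyperbolic measure $\mu$ if $\supp\mu\subseteq U$ and
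$$\cC^u(x)\cap E^s(x)=\cC^s(x)\cap E^u(x)=\{0\}\quad\text{for $\mu$-a.e. }x.$$
A hyperbolic measure separated by some cone pair is called \emph{cone-hyperbolic}.
\end{Def}

\begin{Prop}\label{prop:examples}
Let $\mu$ be hyperbolic, with $E^s$ and $E^u$ of constant positive dimensions. Then $\mu$ is cone-hyperbolic in each of the following cases.
\begin{enumerate}
\item $E^s\oplus E^u$ extends to a dominated splitting over $\supp\mu$.
\item $E^s\oplus E^u$ extends to an invariant splitting $E\oplus F$ over an open set $U\supseteq\supp\mu$ which is continuous at $\mu$-almost every point.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) In an adapted metric \cite{Go} the domination holds in one step. Extend the splitting continuously to a neighborhood and take the cones $\|v^u\|\le\|v^s\|$ and $\|v^s\|\le\|v^u\|$. They are strictly invariant over $\supp\mu$, hence invariant nearby.

(2) Take the closures of $\bigcup_xE(x)$ and $\bigcup_xF(x)$ in $T_UM$. At a continuity point their fibers are $E(x)$ and $F(x)$.
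\end{proof}

Case (1) contains the ergodic quasi-limit-dominated measures of \cite{ST}, by Appendix A of that paper. Case (2) contains the setting of \cite{CMZ}. The next example lies outside both.

\begin{Ex}
Let $g,k$ be nondecreasing $C^1$ circle maps of degree one, and define on $\mathbb T^2$
$$f(x,y)=\big(x+g(y+k(x)),\ y+k(x)\big),\qquad
Df=\begin{pmatrix}1+g'k'&g'\\ k'&1\end{pmatrix}.$$
The sets $\cC^u=\{v_1v_2\ge0\}$ and $\cC^s=\{v_1v_2\le0\}$ form a cone pair on $\mathbb T^2$. The norm $|v_1|+|v_2|$ is not decreased by $Df$ on $\cC^u$, nor by $Df^{-1}$ on $\cC^s$. So this pair separates every hyperbolic measure.

If $g(0)=k(0)=0$ and $k'(0)=0<g'(0)$, then the origin is a fixed point at which $Df$ is a Jordan block, and there is no invariant splitting there. For $g(y)=y$ and $k(x)=x-\frac1{2\pi}\sin2\pi x$ we get Lewowicz's map, which is conjugate to a linear Anosov map \cite{Le}. Its measure of maximal entropy is ergodic and cone-hyperbolic, and its support contains the origin.
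\end{Ex}

Let $\nu,\nu'$ be ergodic and let $W$ be a compact invariant set. We say that $\nu$ is \emph{connected to $\nu'$ in $W$} if some $z\in W$ satisfies
$$\frac1n\sum_{j=0}^{n-1}\delta_{f^{-j}z}\to\nu,\qquad\frac1n\sum_{j=0}^{n-1}\delta_{f^jz}\to\nu'.$$
For instance, $z$ may be any intersection point, transverse or not, of the unstable set of a typical point of $\nu$ with the stable set of a typical point of $\nu'$.

\subsection{Tower Shifts}

Consider a directed graph with finitely many vertices and countably many edges. Each edge $e$ has a length $|e|\ge1$, and there are finitely many edges of each length. The associated \emph{tower shift} $(\Sigma,\sigma)$ is the two-sided countable Markov shift with states $(e,j)$, $0\le j<|e|$. Its transitions are $(e,j)\to(e,j+1)$, and $(e,|e|-1)\to(e',0)$ whenever $e'$ starts where $e$ ends. The metric is $\exp(-\min\{|i|:a_i\ne b_i\})$. The \emph{base} $\Sigma_0$ is the set of sequences whose state at time $0$ has the form $(e,0)$.

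Each strongly connected part of the graph that contains a cycle defines an irreducible Markov shift $\Sigma'\subseteq\Sigma$, called a \emph{component}. There are finitely many components, and every ergodic measure is carried by one of them.

An invariant measure $\mu$ of a map $T$ is \emph{Bernoulli up to a period} if $\mu=\frac1p\sum_{j<p}T^j_*\mu_0$, where $\mu_0$ is $T^p$-invariant and $(T^p,\mu_0)$ is isomorphic to a Bernoulli scheme, possibly trivial. This property passes to factors \cite{Or}.

We use three known facts about an irreducible countable Markov shift $\Sigma'$ of period $p$ and finite entropy $h$.
\begin{enumerate}
\item[(M1)] A bounded H\"older function on $\Sigma'$ has at most one equilibrium state. It is Bernoulli up to the period $p$, with $\mu_0$ its normalized restriction to a cyclic class (\cite{BS}, \cite[Sections 3, 4]{Sa11}).
\item[(M2)] If a measure of maximal entropy exists, it is a stationary Markov chain with transition probabilities $e^{-h}R(b)/R(a)$ for $a\to b$, where $R>0$ and $\sum_{b:a\to b}R(b)=e^hR(a)$ \cite{Gu}. By the convergence theorem for Markov chains, the number of closed paths of length $n$ at a fixed state is then at least $ce^{nh}$ for some $c>0$ and all large $n\in p\mathbb N$.
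\item[(M3)] Suppose that the return time to some state of this chain has an exponential moment. Then the chain conditioned on a cyclic class is strongly mixing under $\sigma^p$, with exponentially decaying mixing coefficients (\cite{NT}; see also \cite[Section 3]{Br}).
\end{enumerate}

\section{Results}

\subsection{Markov Coding and Horseshoes}

\begin{Thm}\label{thm:main}
Let $f\in\Diff^1(M)$ have a cone pair on $U$ which separates the $\chi$-hyperbolic measures $\mu_1,\dots,\mu_r$. Let $W\subseteq U$ be a compact invariant set containing their supports. Then there are a tower shift $(\Sigma,\sigma)$, a H\"older map $\pi:\Sigma\to U$, and an open convex set $\cV\subseteq\m_f(M)$ containing all $\mu_i$, with the following properties.
\begin{enumerate}
\item $\pi\circ\sigma=f\circ\pi$ and $\sup_x\#\pi^{-1}(x)<\infty$. In particular, $\pi$ preserves the entropy of every invariant measure.
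\item Every ergodic $\nu\in\cV$ supported in $W$ equals $\pi_*\hat\nu$ for an ergodic measure $\hat\nu$ on $\Sigma$.
\item Every invariant measure carried by $\pi(\Sigma)$ has $s$ exponents $\le-\chi/2$ and $u$ exponents $\ge\chi/2$. The image of every compact invariant subset of $\Sigma$ is a hyperbolic set.
\item If $\hat\nu$ is $\sigma$-invariant and $\pi_*\hat\nu\in\cV$, then $\hat\nu(\Sigma_0)\ge\frac12$.
\item Given a family of measures as in \textup{(2)}, each connected to each other one in $W$, all of them lift to a single component of $\Sigma$.
\end{enumerate}
\end{Thm}

\begin{Rem}
In particular, every ergodic cone-hyperbolic measure is coded. When $U=M$ we may take $W=M$, and then all ergodic measures near it are coded by the same shift. In contrast with \cite{Sa13,BO}, we do not claim that one shift codes all $\chi$-hyperbolic measures, and $\Sigma$ need not be locally compact. On the other hand, the fibers are uniformly bounded and there are only finitely many components.
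\end{Rem}

Theorem \ref{thm:main} is proved in Sections \ref{sec:shadow} and \ref{sec:coding}. Its first consequence extends parts (1)--(3) of \cite[Theorem 3.17]{ST}, and the corresponding approximation statements of \cite{Ge,CMZ}, to cone-hyperbolic measures.

\begin{Cor}\label{cor:horseshoe}
Let $\mu$ be ergodic, nonatomic and cone-hyperbolic. For every $\epsilon>0$ and every neighborhood $\mathcal N$ of $\mu$ there is a horseshoe $H$, at Hausdorff distance less than $\epsilon$ from $\supp\mu$, with $h_{top}(f|_H)>h_\mu(f)-\epsilon$ and $\m_f(H)\subseteq\mathcal N$.
\end{Cor}

\subsection{Equilibrium States and Periodic Orbits}

\begin{Thm}\label{thm:eq}
Let $f\in\Diff^1(M)$ and let $\varphi:M\to\R$ be H\"older continuous.
\begin{enumerate}
\item At most countably many ergodic equilibrium states of $\varphi$ are cone-hyperbolic.
\item Each of them is Bernoulli up to a period.
\item Two of them coincide if they are separated by the same cone pair on $U$ and each is connected to the other in a compact invariant subset of $U$.
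\item If some ergodic measure of maximal entropy is cone-hyperbolic, then for some $p\ge1$
$$\liminf_{n\to\infty,\ p\mid n}e^{-nh_{top}(f)}\,\#\{x:\ f^nx=x,\ x\text{ hyperbolic}\}>0.$$
\end{enumerate}
\end{Thm}

In the situation of (4), the results of \cite[Theorem 3.6]{ST} and \cite{CMZ} give only the exponential growth rate.

\subsection{Finiteness and Exponential Mixing}

\begin{Thm}\label{thm:mixing}
Let $f\in\Diff^1(M)$ have a cone pair on $M$, and let $h=h_{top}(f)>0$. Assume:
\begin{enumerate}
\item[(i)] every limit of ergodic measures whose entropies tend to $h$ has entropy $h$;
\item[(ii)] for some $\chi>0$, every ergodic measure of entropy $h$ is $\chi$-hyperbolic and separated by the pair.
\end{enumerate}
Then the ergodic measures of maximal entropy form a nonempty finite set. Each has the form $\frac1p\sum_{j<p}f^j_*\mu_0$, where $(f^p,\mu_0)$ is Bernoulli, and for all H\"older functions $\phi,\psi$
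$$\int\phi\cdot(\psi\circ f^{pn})\,d\mu_0-\int\phi\,d\mu_0\int\psi\,d\mu_0\longrightarrow0\quad\text{exponentially fast.}$$
\end{Thm}

\begin{Thm}\label{thm:dom}
Let $f\in\Diff^1(M)$ have a dominated splitting $TM=E\oplus F$ and positive entropy. Suppose that there are $N\ge1$, $c>0$ and $h_0<h_{top}(f)$ such that every ergodic $\nu$ with $h_\nu(f)>h_0$ satisfies
\begin{equation}\label{eq:gap}
\frac1N\int\log\|Df^N|_E\|\,d\nu\le-c,\qquad\frac1N\int\log\|Df^{-N}|_F\|\,d\nu\le-c.
\end{equation}
Then the conclusions of Theorem \ref{thm:mixing} and of Theorem \ref{thm:eq}\textup{(4)} hold.

Condition \eqref{eq:gap} is satisfied when $E$ is quasi-conformal or uniformly contracting, and $F$ is quasi-conformal or uniformly expanding.
\end{Thm}

\begin{Rem}
The last sentence covers all cases of \cite[Theorem 3.23]{ST}; in the partially hyperbolic cases the entropy is positive by \cite{CaT}. There it is shown that horseshoes approximate the topological entropy, and the existence of a maximal entropy measure in the quasi-conformal cases is left open. Existence is the easy part of Theorem \ref{thm:dom}. Finiteness and mixing come from the coding.
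\end{Rem}

Corollary \ref{cor:horseshoe} and Theorems \ref{thm:eq}--\ref{thm:dom} are proved in Section \ref{sec:appl}.

\section{Good Segments \& Shadowing Lemma}\label{sec:shadow}

Fix the data of Theorem \ref{thm:main} and put
$$\Lambda=\max\{1,\log\|Df\|,\log\|Df^{-1}\|\},\qquad\lambda=\frac\chi2,\qquad\theta=\frac{\chi}{2(\chi+\Lambda)}.$$
Intervals are intervals of integers, and $|J|$ is the cardinality of $J$.

\subsection{Good Intervals and Cuts}

Given a sequence of points $(x_j)$ and a set $Y\subseteq M$, let $\out(J)=\#\{j\in J:x_j\notin Y\}$. An interval $[t,t']$ is \emph{$Y$-good} if
$$\out([t,t+j])\le\theta j\quad\text{and}\quad\out([t'-j,t'])\le\theta j\qquad(0\le j\le t'-t).$$
Then $x_t,x_{t'}\in Y$. Hence the union of two adjacent good intervals, sharing one endpoint, is good. A good interval with $t<t'$ is \emph{$Y$-prime} if it is not such a union of two shorter ones.

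A time $t$ is a \emph{$Y$-cut} of a bi-infinite sequence if $\out([t,t+j])\le\theta j$ and $\out([t-j,t])\le\theta j$ for all $j\ge0$. The interval between two cuts is good, and it is prime if the cuts are consecutive. Conversely, if $\Z$ is divided into adjacent good intervals, then the division points are cuts. If these intervals are prime, there are no other cuts.

A time which is not a cut is an endpoint of an interval $J$ with $\out(J)>\theta|J|/2$. The maximal ergodic inequality, for $f$ and for $f^{-1}$, therefore gives
\begin{equation}\label{eq:max}
\nu\{x:\ 0\text{ is not a $Y$-cut of the orbit of }x\}\le\frac4\theta\,\nu(M\setminus Y)
\end{equation}
for all $\nu\in\m_f(M)$ and all Borel sets $Y$.

\subsection{Choice of the Block}

Let $U_m=\bigcap_{|j|\le m}f^jU$, an open set containing $W$. For $y\in U_m$ put
$$\cC^s_m(y)=Df^{-m}\cC^s(f^my),\qquad\cC^u_m(y)=Df^m\cC^u(f^{-m}y).$$
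These cone fields are closed and decrease with $m$. Let $G_{N,m}$ be the open set of points which have a neighborhood $O\subseteq U_m$ with a smooth chart $(\xi,\eta):O\to\R^s\times\R^u$ such that, for all $y\in O$,
\begin{equation}\label{eq:block}
\begin{aligned}
|d\eta(v)|&\le\tfrac1{10}|d\xi(v)|,&\|Df^Nv\|&\le e^{-\chi N}\|v\|&&\text{for }v\in\cC^s_m(y),\\
|d\xi(v)|&\le\tfrac1{10}|d\eta(v)|,&\|Df^{-N}v\|&\le e^{-\chi N}\|v\|&&\text{for }v\in\cC^u_m(y).
\end{aligned}
\end{equation}

\begin{Lem}
There are $N,m$ with $\mu_i(G_{N,m})>1-\theta/100$ for all $i$.
\end{Lem}

\begin{proof}
We first show that $\bigcap_m\cC^u_m(x)\subseteq E^u(x)$ for $\mu_i$-a.e.\ $x$. Let $v$ belong to this intersection and have a nonzero component in $E^s(x)$. Then $Df^{-m}v\in\cC^u(f^{-m}x)$, and its angle with $E^s(f^{-m}x)$ tends to zero. But the angle between $\cC^u$ and $E^s$ is positive almost everywhere. By Poincar\'e recurrence it does not tend to zero along a typical backward orbit. This proves the inclusion. Similarly $\bigcap_m\cC^s_m(x)\subseteq E^s(x)$.

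Choose $N$ so that $\|Df^N|_{E^s(x)}\|<e^{-\chi N}$ and $\|Df^{-N}|_{E^u(x)}\|<e^{-\chi N}$ on a set of $\mu_i$-measure greater than $1-\theta/100$, for every $i$. At a typical point $x$ of this set take a chart with $d\eta=0$ on $E^s(x)$ and $d\xi=0$ on $E^u(x)$.

We claim that $x\in G_{N,m}$ for all large $m$. Otherwise there are unit vectors violating \eqref{eq:block}, with $m\to\infty$ and base points tending to $x$. They accumulate on a vector of $E^s(x)$ or $E^u(x)$, where the corresponding inequalities are strict. This is a contradiction. Fatou's lemma finishes the proof.
\end{proof}

Fix such $N,m$ and write $G=G_{N,m}$. Choose a compact set $K\subseteq G$ such that
$$\cV=\{\nu\in\m_f(M):\ \nu(\operatorname{int}K)>1-\theta/100\}$$
contains all $\mu_i$. The set $\cV$ is open and convex.

Let $K_i$ and $W_i$ be the closed $i\beta$-neighborhoods of $K$ and $W$, where $\beta>0$ is so small that $K_7\subseteq G$ and $W_7\subseteq U_m$. We say that $x$ is \emph{$i$-good on $I$} if $f^jx\in W_i$ for $j\in I$ and $I$ is $K_i$-good for the orbit of $x$. If moreover $d(f^jx,f^jy)\le\beta$ for $j\in I$, then $y$ is $(i+1)$-good on $I$.

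Cover $K_7$ by finitely many charts satisfying \eqref{eq:block}. On $\R^s\times\R^u$ use the maximum of the two Euclidean norms. After shrinking the charts, there are $L\ge1$ and $r_0\in(0,\beta]$ such that their differentials distort norms by a factor at most $L$, and each ball $B(x,2r_0)$ with $x\in K_7$ lies in one chart domain. Only these charts are used below.

\begin{Lem}\label{lem:linear}
If $f^jx\in U_m$ for $j\in I=[t,t']$, there are subspaces $E_j\subseteq\cC^s_m(f^jx)$ and $F_j\subseteq\cC^u_m(f^jx)$, $j\in I$, of dimensions $s$ and $u$, invariant under $Df$ along $I$. If $x$ is $7$-good on $I$, then any such subspaces satisfy
$$\|Df^j|_{E_t}\|\le C_0e^{-\lambda j},\qquad\|Df^{-j}|_{F_{t'}}\|\le C_0e^{-\lambda j}\qquad(0\le j\le t'-t),$$
where $C_0=e^{N\Lambda}$.
\end{Lem}

\begin{proof}
Pull back a subspace of $\cC^s(f^{t'+m}x)$ and push forward a subspace of $\cC^u(f^{t-m}x)$. This gives $E_j$ and $F_j$.

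For a unit vector $v\in E_t$ put $l_i=\log\|Df^iv\|$. For $0\le i<j$, the difference $l_{i+N}-l_i$ is at most $-\chi N$ if $f^{t+i}x\in G$, and at most $\Lambda N$ in any case. Therefore
$$Nl_j-N^2\Lambda\le\sum_{i<N}(l_{j+i}-l_i)=\sum_{i<j}(l_{i+N}-l_i)\le N\big(-\chi+(\chi+\Lambda)\theta\big)j=-N\lambda j.$$
The estimate for $F_{t'}$ is symmetric.
\end{proof}

\subsection{The Branch of a Good Segment}

Without domination we cannot assume that Bowen balls are connected, so we measure closeness along paths. For a finite interval $I$ define
$$\ell_I(x,y)=\inf_c\ \max_{j\in I}\ \operatorname{length}(f^j\circ c),$$
where $c$ runs over Lipschitz paths from $x$ to $y$. This is a metric. It increases with $I$, and $\ell_{\{j\}}(x,y)=d(f^jx,f^jy)$. Extending $I$ by at most $n$ steps on each side multiplies it by at most $e^{\Lambda n}$.

Fix $n_0\ge1$ with $C_0L^2e^{-\lambda n_0}\le\frac1{10}$. Put $C_1=3C_0L$ and $r_1=r_0/(2C_1)$.

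\begin{Lem}\label{lem:branch}
Let $x$ be $6$-good on $I=[t,t']$, with $t'-t\ge n_0$. Let $(\xi,\eta)$ and $(\xi',\eta')$ be charts whose domains contain $B(f^tx,r_0)$ and $B(f^{t'}x,r_0)$. Put
$$\Psi(y)=\big(\xi(f^ty),\eta'(f^{t'}y)\big),$$
and let $Q$ be the open ball of radius $r_1$ about $\Psi(x)$. There is a $C^1$ map $\Phi:Q\to M$ with $\Psi\circ\Phi=\mathrm{id}$ and $\Phi(\Psi(x))=x$ such that:
\begin{enumerate}
\item[(a)] for $j\in I$, the map $f^j\circ\Phi$ has Lipschitz constant at most $C_1e^{-\lambda\min\{j-t,t'-j\}}$;
\item[(b)] $H^\eta=\eta\circ f^t\circ\Phi$ and $H^\xi=\xi'\circ f^{t'}\circ\Phi$ have Lipschitz constant at most $\frac14$;
\item[(c)] if $\ell_I(x,y)<r_1/L$, then $|\Psi(y)-\Psi(x)|\le L\ell_I(x,y)$ and $y=\Phi(\Psi(y))$.
\end{enumerate}
\end{Lem}

\begin{proof}
We may take $I=[0,n]$. Let $T=\{y:d(f^jx,f^jy)<r_0\text{ for }j\in I\}$. Every $y\in T$ is $7$-good on $I$. Take $E_j,F_j$ along the orbit of $y$ from Lemma \ref{lem:linear}. By \eqref{eq:block}, $T_yM=E_0\oplus F_0$.

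Write $v\in T_yM$ as $v^s+v^u$ accordingly, and put $a=|d\xi(v^s)|$ and $b=|d\eta'(Df^nv^u)|$. Then $\|v^s\|\le La$ and $\|Df^nv^u\|\le Lb$, so
$$\|Df^jv^s\|\le C_0Le^{-\lambda j}a,\qquad\|Df^jv^u\|\le C_0Le^{-\lambda(n-j)}b.$$
In particular, the chart norm of $v^u$ is at most $b/10$, and that of $Df^nv^s$ is at most $a/10$. It follows that $|D\Psi(v)|\ge\frac9{10}\max\{a,b\}$. Using \eqref{eq:block} once more, we get
\begin{equation}\label{eq:cross}
\begin{gathered}
\|Df^jv\|\le C_1e^{-\lambda\min\{j,n-j\}}|D\Psi(v)|,\\
\max\{|d\eta(v)|,|d\xi'(Df^nv)|\}\le\tfrac{a+b}{10}\le\tfrac14|D\Psi(v)|.
\end{gathered}
\end{equation}

Thus $\Psi$ is a local diffeomorphism on $T$. Consider a partial lift, starting at $x$, of a radius of $Q$. By \eqref{eq:cross} it has bounded speed, and each of its iterates $f^j$, $j\in I$, has length at most $C_1r_1=r_0/2$. So it stays in a compact subset of $T$, and the whole radius lifts. The lifts depend continuously on the radius, and they define an inverse branch $\Phi:Q\to T$.

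Since $Q$ is convex, \eqref{eq:cross} gives (a) and (b). For (c), take a path $c$ from $x$ to $y$ whose iterates over $I$ have length less than $r_1/L$. It lies in $T$, and $\Psi\circ c$ lies in $Q$. Uniqueness of lifts gives $c=\Phi\circ\Psi\circ c$. The inequality follows from the definition of $L$.
\end{proof}

\subsection{Shadowing Lemma}

A \emph{$\delta$-pseudo-orbit} is a finite or bi-infinite list of adjacent intervals $I_k=[t_k,t_{k+1}]$, $t_k<t_{k+1}$, and points $x_k$, such that $x_k$ is $5$-good on $I_k$ and
$$d(f^{t_k}x_{k-1},f^{t_k}x_k)\le\delta.$$
A point $y$ \emph{$\rho$-follows} it if $\ell_{I_k}(x_k,y)\le\rho$ for all $k$. There is no lower bound on the lengths of the segments.

\begin{Prop}\label{prop:shadow}
There are $C\ge1$ and $\rho_0>0$ such that the following holds for $0<\delta\le\rho\le\rho_0$.
\begin{enumerate}
\item[(a)] Every bi-infinite $\delta$-pseudo-orbit is $C\delta$-followed by some point.
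\item[(b)] If $y$ and $y'$ both $\rho$-follow a finite $\delta$-pseudo-orbit occupying $I=[t,t']$, then $\ell_I(y,y')\le C\rho$ and
$$d(f^jy,f^jy')\le C\rho\,e^{-\lambda\min\{j-t,t'-j\}}\qquad(j\in I).$$
\end{enumerate}
In particular, at most one point $\rho_0$-follows a given bi-infinite $\delta$-pseudo-orbit.
\end{Prop}

\begin{proof}
We decrease $\rho_0$ and increase $C$ finitely many times without comment. If $t'-t<n_0$, then (b) follows from the elementary properties of $\ell_I$. We exclude this case.

{\bf Step 1.} {\it Long segments.} Suppose that $t_{k+1}-t_k\ge n_0$ for all $k$. In this step the $x_k$ need only be $6$-good. At each junction $t_k$ choose one chart whose domain contains $B(f^{t_k}x_k,2r_0)$, and use it for both adjacent segments. At the right end of a finite list, choose a chart about the last point. Lemma \ref{lem:branch} gives $\Psi_k,Q_k,\Phi_k,H^\xi_k,H^\eta_k$.

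For $a_k\in Q_k$, the points $\Phi_k(a_k)$ all coincide exactly when their coordinates match at every junction, that is, when
\begin{equation}\label{eq:fixed}
a_k=\big(H^\xi_{k-1}(a_{k-1}),\,H^\eta_{k+1}(a_{k+1})\big)\quad\text{for all }k.
\end{equation}
For a finite list, two entries on the right are undefined: the first entry for the first $k$, and the second entry for the last $k$. We treat them as parameters, within $L\rho$ of the corresponding entries of $\Psi_k(x_k)$.

In the supremum norm, the right side of \eqref{eq:fixed} is a $\frac14$-contraction. It moves the sequence $(\Psi_k(x_k))$ by at most $L\rho$. So it has a unique fixed point in the closed ball of radius $2L\rho<r_1$ about this sequence, and the fixed point is a $1$-Lipschitz function of the parameters.

For a bi-infinite list take $\rho=\delta$. By Lemma \ref{lem:branch}(a), the fixed point gives a point which $2C_1L\delta$-follows the list.

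For a finite list, Lemma \ref{lem:branch}(c) shows that $(\Psi_k(y))$ and $(\Psi_k(y'))$ are the fixed points for two values of the parameters, at distance at most $2L\rho$. Interpolate linearly between these values. This produces a path from $y$ to $y'$ whose iterates over $I$ have length at most $2C_1L\rho$.

{\bf Step 2.} {\it Arbitrary lengths.} Arrange the segments into consecutive groups of duration at least $n_0$, each with a distinguished segment, so that the rest of the group occupies fewer than $n_0$ steps on either side of that segment. To do this, start at a junction (the left end, for a finite list) and collect segments until the duration first reaches $n_0$; distinguish the last one and repeat. Proceed symmetrically into the past. In a finite list, attach any remainder to the last group.

Let $C_2=n_0e^{\Lambda n_0}$. If $x_k$ is distinguished and $x_l$ belongs to its group, adding up the jumps gives $\ell_{I_l}(x_k,x_l)\le C_2\delta$. Hence $x_k$ is $6$-good on the whole interval of its group. Replace each group by this one orbit. The new list has long segments and jumps at most $(2C_2+1)\delta$.

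A point which $\rho$-follows the old list $e^{\Lambda n_0}\rho$-follows the new one. A point which $\rho$-follows the new list $(\rho+C_2\delta)$-follows the old one. So Step 1 gives (a) and the first inequality of (b).

{\bf Step 3.} {\it Exponential estimate.} The point $y$ is $6$-good on every $I_k$, hence on $I$. Apply Lemma \ref{lem:branch} to the single segment of $y$ over $I$. Since $\ell_I(y,y')<r_1/L$, parts (c) and (a) of that lemma give the second inequality of (b).
\end{proof}

\section{Construction of the Coding}\label{sec:coding}

Fix $\delta>0$ so small that $\rho=C\delta$ satisfies $(C+1)\rho\le\rho_0$ and $2\rho\le\beta$. Let $\cP$ be a finite Borel partition of $M$ into \emph{cells} of diameter at most $\delta$. Let $A$ be the union of the cells meeting $K_2$, and $B$ the union of those meeting $K_4$. Then
$$K_2\subseteq A\subseteq K_3,\qquad K_4\subseteq B\subseteq K_5.$$
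Goodness and cuts for $A$ and $B$ depend only on the \emph{itinerary}, that is, on the sequence of cells.

\subsection{A Redundant Coding}

For $n\ge1$ let $S_n$ be the set of points whose orbit over $[0,n]$ lies in $W_1$ and makes $[0,n]$ a $B$-prime interval. Choose finitely many points of $S_n$ so that each $x\in S_n$ is within $\ell_{[0,n]}$-distance $\delta$ of a chosen point with the same itinerary on $[0,n]$. The chosen orbit segments are the \emph{letters} of length $n$.

A \emph{path} is a finite or bi-infinite list of letters, placed on adjacent intervals, such that the last cell of each letter is the first cell of the next. A path is a $\delta$-pseudo-orbit and has a well-defined itinerary. The junctions of a bi-infinite path are exactly its $B$-cuts. A finite interval carries only finitely many paths.

For a bi-infinite path $v$, let $\varpi(v)$ be the unique point which $\rho$-follows $v$. The map $\varpi$ conjugates the shift of time to $f$, in the sense that shifting $v$ by one step replaces $\varpi(v)$ by $f\varpi(v)$. Since $2\rho\le\beta$, the definitions of $A$ and $B$ give two synchronization properties.
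\begin{enumerate}
\item[(S1)] Every $K_1$-cut of the orbit of $\varpi(v)$ is an $A$-cut of $v$.
\item[(S2)] If $\varpi(v)=\varpi(w)$, then every $A$-cut of $v$ is a junction of $w$. This includes the case $w=v$.
\end{enumerate}

Let $X$ be the set of points whose orbit lies in $W_1$ and has $K_1$-cuts unbounded above and below. Every $x\in X$ has the form $\varpi(v)$: divide its orbit at the $B$-cuts and replace each part by a nearby letter with the same itinerary.

Call two finite paths on the same interval \emph{parallel} if some point $\rho$-follows both.

\begin{Lem}\label{lem:subst}
Let $v,w$ be bi-infinite paths. Suppose that $w$ is obtained from $v$ by replacing finitely many consecutive finite subpaths $\gamma_i$ by parallel paths $\omega_i$. Then $\varpi(w)=\varpi(v)$.
\end{Lem}

\begin{proof}
Let $x=\varpi(v)$, and let $z_i$ $\rho$-follow both $\gamma_i$ and $\omega_i$ on their common interval $J_i$. Proposition \ref{prop:shadow}(b), applied to $\gamma_i$, gives $\ell_{J_i}(x,z_i)\le C\rho$. So $x$ $(C+1)\rho$-follows $\omega_i$. Hence $x$ $\rho_0$-follows $w$, and uniqueness gives $x=\varpi(w)$.
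\end{proof}

\subsection{Minimal Paths}

Fix a total order on the letters. Order the finite paths on a given interval lexicographically, as lists of letters. This is a total order, because no such path is a proper initial part of another.

A bi-infinite path $v$ is \emph{minimal} if one cannot obtain a path with the same image under $\varpi$ by replacing a finite subpath of $v$ with a smaller one. It is \emph{regular} if its $A$-cuts are unbounded above and below.

\begin{Lem}\label{lem:minimal}
\begin{enumerate}
\item[(a)] Every $x\in X$ is the image of a regular minimal path.
\item[(b)] Let $v,w$ be minimal paths with the same image. If $t<t'$ are junctions of both, and $v,w$ have the same cells at $t$ and $t'$, then they coincide on $[t,t']$.
\item[(c)] Every point is the image of at most $(\#\cP)^2$ regular minimal paths.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) List the $K_1$-cuts of $x$ as $t_k$, $k\in\Z$. By (S1) and (S2), all paths in the nonempty set $\varpi^{-1}(x)$ are regular and have junctions at all $t_k$. This set is therefore a closed subset of the product of the finite sets of paths on the intervals $[t_k,t_{k+1}]$, and so it is compact.

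Choose $v^k\in\varpi^{-1}(x)$ whose restriction to $[t_{-k},t_k]$ is smallest, and let $v$ be a limit point of $(v^k)$. Suppose that a replacement on a finite interval improves $v$. For a suitable large $k$, the same replacement can be made in $v^k$, inside $[t_{-k},t_k]$. The new path is still $\rho$-followed by $x$, since this is a condition on individual letters. This contradicts the choice of $v^k$.

(b) Otherwise, replace the larger restriction by the smaller. The result is a path which is $\rho$-followed by the same point, contradicting minimality.

(c) Take finitely many distinct regular minimal paths with the same image. Choose $A$-cuts $t<t'$ of the first one, so far apart that the paths differ pairwise on $[t,t']$. By (S2), $t$ and $t'$ are junctions of all of them. By (b), their pairs of cells at $t,t'$ are distinct.
\end{proof}

\subsection{The Tower Shift}

A \emph{piece} is a finite path whose itinerary is $A$-prime. The regular paths are exactly the bi-infinite concatenations of pieces, and the division points are the $A$-cuts. We regard finite paths up to translation in time, and write $\gamma^-$ and $\gamma^+$ for the first and last cells of $\gamma$.

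For a piece $\gamma$ and a set of cells $D\subseteq\cP$, define
$$T_\gamma(D)=\big\{\omega^+:\ \omega\text{ is parallel to }\gamma,\text{ and either }\omega^-\in D,\text{ or }\omega^-=\gamma^-\text{ and }\omega<\gamma\big\}.$$
Here $\omega$ may be any finite path. The set $D$ will record the cells reached by smaller competitors of a given path.

Define a graph as follows. Its vertices are the pairs $(P,D)$ with $P\in\cP$ and $D\subseteq\cP\setminus\{P\}$. For each piece $\gamma$ and each $D$ with $\gamma^-\notin D$ and $\gamma^+\notin T_\gamma(D)$, there is an edge
$$(\gamma^-,D)\longrightarrow(\gamma^+,T_\gamma(D)),$$
labelled by $\gamma$, whose length is the duration of $\gamma$. There are finitely many vertices, and finitely many edges of each length. Let $\Sigma$ be the tower shift of this graph.

Reading the labels of $\hat v\in\Sigma$ gives a regular path $\iota(\hat v)$. Its $A$-cuts are exactly the times $t$ with $\sigma^t\hat v\in\Sigma_0$. Put $\pi=\varpi\circ\iota$.

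\begin{Lem}\label{lem:graph}
The image of $\iota$ is the set of regular minimal paths, and $\iota$ is at most $2^{\#\cP}$-to-one.
\end{Lem}

\begin{proof}
Let $v=\iota(\hat v)$ have pieces $\gamma_k$, and let $D_k$ be the set recorded at the beginning of $\gamma_k$. Suppose that $v$ is not minimal, and let $w$ improve it. By (S2), $w$ splits into finite paths $\omega_k$ on the same intervals as the $\gamma_k$. Each $\omega_k$ is parallel to $\gamma_k$, since $\varpi(v)$ $\rho$-follows both.

At the first index $i$ with $\omega_i\ne\gamma_i$ we have $\omega_i^-=\gamma_i^-$ and $\omega_i<\gamma_i$. By induction, $\omega_k^+\in D_{k+1}$ for all $k\ge i$. For large $k$ we have $\omega_k=\gamma_k$, so $\gamma_k^+\in D_{k+1}$. The definition of the edges forbids this.

Conversely, let $v$ be regular and minimal, with pieces $\gamma_k$. Let $D_k$ be the set of last cells of all paths $\omega_i\omega_{i+1}\cdots\omega_{k-1}$, $i<k$, such that every $\omega_l$ is parallel to $\gamma_l$, $\omega_i^-=\gamma_i^-$ and $\omega_i<\gamma_i$. Then $D_{k+1}=T_{\gamma_k}(D_k)$. If $\gamma_k^-\in D_k$, one of these paths can be substituted into $v$. By Lemma \ref{lem:subst} this does not change the image, contradicting minimality. So the pairs $(\gamma_k,D_k)$ are edges, and $v$ lies in the image of $\iota$.

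Finally, $v$ and $D_k$ determine $D_l$ for all $l\ge k$. Hence finitely many distinct preimages of $v$ have distinct sets $D_k$ when $k$ is negative enough.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

Suppose that two points of $\Sigma$ agree on $[-n,n]$. Their paths share a finite subpath on an interval containing $[-n,n]$. By Proposition \ref{prop:shadow}(b), their images are within $C\rho e^{-\lambda n}$. So $\pi$ is H\"older. Also $\pi(\Sigma)\subseteq W_2\subseteq U$.

\smallskip
(1) By Lemmas \ref{lem:minimal} and \ref{lem:graph}, the fibers of $\pi$ have at most $(\#\cP)^22^{\#\cP}$ points. Finite extensions preserve entropy, by the Abramov--Rokhlin formula.

\smallskip
(2) By \eqref{eq:max}, for every $\nu\in\cV$,
\begin{equation}\label{eq:96}
\nu\{x:\ 0\text{ is a $K$-cut of the orbit of }x\}>0.96.
\end{equation}
If $\nu$ is ergodic and supported in $W$, it follows that $\nu(X)=1$. By Lemmas \ref{lem:minimal} and \ref{lem:graph}, $X\subseteq\pi(\Sigma)$. The set $\pi(\Sigma)$ is Borel, because $\pi$ is continuous and finite-to-one. Integrating the uniform probabilities on the fibers against $\nu$ gives an invariant lift, as in \cite[Section 13]{Sa13}. Almost every ergodic component of it is again a lift. The same argument lifts $\nu$ to any component $\Sigma'$ with $\nu(\pi(\Sigma'))=1$.

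\smallskip
(3) The point $x=\pi(\hat v)$ is $6$-good on the interval between any two junctions of $\iota(\hat v)$. By Lemma \ref{lem:linear} and compactness, there are invariant subspaces $E_j\subseteq\cC^s_m(f^jx)$ and $F_j\subseteq\cC^u_m(f^jx)$ for all $j\in\Z$. At each junction $t$ they are uniformly transverse, and
$$\|Df^j|_{E_t}\|\le C_0e^{-\lambda j},\qquad\|Df^{-j}|_{F_t}\|\le C_0e^{-\lambda j}\qquad(j\ge0).$$
This gives the bounds on the exponents. A compact invariant subset of $\Sigma$ uses finitely many states, so its junctions have bounded gaps. The estimates then hold at all times, with a larger constant.

\smallskip
(4) This follows from \eqref{eq:96} and (S1).

\smallskip
(5) There are finitely many components, so it suffices to treat a finite family $\nu_1,\dots,\nu_q$. Let $Y$ be the closed set of points of $W$ whose orbit has a $K$-cut at time $0$. Let $Y_i\subseteq Y$ be the support of $\nu_i|_Y$. Then $\nu_i(Y_i)>0.96$.

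{\bf Step 1.} {\it Any $y\in Y_i$ can be joined to any $y'\in Y_j$ by a finite $\delta$-pseudo-orbit of $0$-good segments which starts within $\delta/2$ of $y$ and ends within $\delta/2$ of $y'$.}

For $i=j$, ergodicity gives an orbit segment from $Y\cap B(y,\delta/2)$ to $Y\cap B(y',\delta/2)$. It is $0$-good.

For $i\ne j$, let $z\in W$ connect $\nu_i$ to $\nu_j$, and count the times at which its orbit is outside $K$. Since $\nu_i,\nu_j\in\cV$, there is a constant $c$ with
$$\out([-a,a'])\le\theta(a+a')/100+c\qquad(a,a'\ge0).$$
A time in $[0,n]$ which is not a cut is an endpoint of an interval $J$ with $\out(J)>\theta|J|/2$. For large $n$ the displayed bound forces $|J|\le n$, so $J\subseteq[-n,2n]$. Choose a subfamily of these intervals with the same union and multiplicity at most two. It shows that the number of such times is at most
$$\tfrac4\theta\out([-n,2n])\le0.12\,n+4c/\theta.$$
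On the other hand, the forward orbit of $z$ visits the open $\delta/2$-neighborhood of $Y_j$ with lower frequency greater than $0.96$. So one of these visits occurs at a positive cut time. Likewise $z$ visits the $\delta/2$-neighborhood of $Y_i$ at a negative cut time. The segment between the two times is $0$-good. Adding a segment from the case $i=j$ at each end proves the claim.

{\bf Step 2.} {\it Choice of the component.} Pick $y_i\in Y_i$ which returns to $Y_i$ infinitely often in both directions, and which lies in none of the finitely many sets $\pi(\Sigma')$ of zero $\nu_i$-measure. Choose intervals $I_i^k$ increasing to $\Z$ whose endpoints are return times of $y_i$ to $Y_i$.

By Step 1, there is a bi-infinite $\delta$-pseudo-orbit of $0$-good segments whose forward half contains a translate of the segment of $y_i$ over $I^k_i$, for all $i$ and $k$. For its backward half use the past of $y_1$. Let $x$ $\rho$-follow it. Then $x\in X$, so $x=\pi(\hat v)$ for some $\hat v$. From some time on, the edges of $\hat v$ belong to one component $\Sigma'$.

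Fix $i$, and let $\tau_k\to+\infty$ be the times corresponding to time $0$ in the translates of $I_i^k$. By Proposition \ref{prop:shadow}(b), $f^{\tau_k}x\to y_i$. Let $t$ be a $K$-cut of the orbit of $y_i$. For large $k$, the pseudo-orbit can be subdivided at $\tau_k+t$ into $0$-good segments, so $\tau_k+t$ is a $K_1$-cut of the orbit of $x$. By (S1), $\sigma^{\tau_k+t}\hat v\in\Sigma_0$.

There are finitely many edges of each length, so a diagonal argument gives a convergent subsequence of $\sigma^{\tau_k}\hat v$. Its limit lies in $\Sigma'$ and is mapped to $y_i$. By the choice of $y_i$ and ergodicity, $\nu_i(\pi(\Sigma'))=1$. So every $\nu_i$ lifts to $\Sigma'$. \qed

\section{Horseshoes, Equilibrium States \& Mixing}\label{sec:appl}

\subsection{Approximation by Horseshoes}

\begin{proof}[Proof of Corollary \ref{cor:horseshoe}]
Let $\hat\mu$ be an ergodic lift of $\mu$. It is nonatomic and has entropy $h_\mu(f)$. Fix a small $\epsilon'>0$ and a large $k$. Take a cylinder $Z\subseteq\Sigma_0$ of positive measure, defined by the coordinates in $[-k,k]$.

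Let $R_n$ be the set of $\hat v\in Z\cap\sigma^{-n}Z\cap\supp\hat\mu$ such that the first $n$ iterates of $\pi(\hat v)$ are $\epsilon'$-dense in $\supp\mu$ and have empirical measure within $\epsilon'$ of $\mu$, in a fixed convex metric for the weak$^*$ topology. By the ergodic theorem, $\hat\mu(R_n)\ge\hat\mu(Z)^2/3$ for infinitely many $n$.

Apply the Shannon--McMillan--Breiman theorem to a finite coarsening of the partition into states, and use that $\hat\mu$ has no atoms. For a suitable large $n$, the points of $R_n$ give at least $\max\{2,e^{n(h_\mu(f)-\epsilon')}\}$ distinct words $\hat v_0\cdots\hat v_{n-1}$. Keep finitely many of them, subject to this bound.

Let $\Omega\subseteq\Sigma$ be the set of their free concatenations, aligned at the multiples of $n$. All points of $\Omega$ have the same base state at these times. By Lemma \ref{lem:minimal}(b) and the recursion for the sets $D_k$, the map $\pi$ is injective on $\Omega$.

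Hence $\Gamma=\bigcup_{j<n}f^j\pi(\Omega)$ is a finite union of Cantor sets, and so it is zero-dimensional. It is transitive and has entropy at least $h_\mu(f)-\epsilon'$. By Theorem \ref{thm:main}(3) it is hyperbolic.

On each interval $[ln-k,(l+1)n+k]$, a point of $\Omega$ agrees with a translate of a point of $R_n$. Since $\pi$ is H\"older, for large $k$ and small $\epsilon'$ the set $\Gamma$ is within $\epsilon/2$ of $\supp\mu$, and $\m_f(\Gamma)$ lies in the interior of $\mathcal N$.

Being expansive and zero-dimensional, $f|_\Gamma$ is conjugate to a transitive subshift. The uniformly hyperbolic shadowing lemma realizes its finite type approximations as horseshoes which contain $\Gamma$ and converge to it (cf.\ \cite{An}). Limits of invariant measures on these horseshoes are carried by $\Gamma$. A sufficiently close approximation is the required $H$.
\end{proof}

\subsection{Equilibrium States}

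\begin{proof}[Proof of Theorem \ref{thm:eq}]
In any coding given by Theorem \ref{thm:main}, the function $\varphi\circ\pi$ is bounded and H\"older, and $\pi$ preserves entropy. So an ergodic lift of an equilibrium state of $\varphi$ is an equilibrium state of $\varphi\circ\pi$ on the component carrying it. By (M1), each component carries at most one such lift. Consequently:
\begin{equation}\label{eq:finite}
\text{$\cV$ contains only finitely many ergodic equilibrium states supported in $W$.}
\end{equation}

(1) Fix countable bases of $M$ and of $\m_f(M)$. Let $\mu$ be an ergodic equilibrium state separated by a cone pair on $U$. Choose a finite union $O$ of closures of basic open sets with $\supp\mu\subseteq O\subseteq U$. Apply Theorem \ref{thm:main} with $W=\bigcap_{n\in\Z}f^nO$, and choose a basic open set $\cV'$ with $\mu\in\cV'\subseteq\cV$. By \eqref{eq:finite}, only finitely many ergodic equilibrium states belong to $\cV'$ and are supported in $O$. There are countably many pairs $(O,\cV')$.

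(2) This follows from (M1), because the property passes to factors.

(3) Apply Theorem \ref{thm:main} to the two measures, with $W$ containing the two connecting orbits. By part (5) of that theorem they lift to the same component. By (M1) the lifts are equal.

(4) The lift is a measure of maximal entropy of a component of entropy $h_{top}(f)$. By (M2), this component has at least $ce^{nh_{top}(f)}$ points fixed by $\sigma^n$, for large $n$ divisible by its period. By Theorem \ref{thm:main}(1) and (3), $\pi$ maps them, with bounded multiplicity, to hyperbolic points fixed by $f^n$.
\end{proof}

\subsection{Exponential Mixing}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Measures of maximal entropy exist by the variational principle and (i). Their ergodic components have maximal entropy. So by (ii), all of them, ergodic or not, are $\chi$-hyperbolic and separated by the pair.

If there were infinitely many ergodic ones, by (i) they would accumulate on a measure $\mu$ of maximal entropy. This contradicts \eqref{eq:finite} for the coding of $\mu$ with $W=M$.

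Now apply Theorem \ref{thm:main} to the finitely many ergodic ones, with $W=M$. By convexity, $\cV$ contains every measure of maximal entropy. Let $\hat\mu$ be an ergodic lift of an ergodic one, carried by the component $\Sigma'$. Let $e_n$ be the number of edges of length $n$ in $\Sigma'$. We claim that
\begin{equation}\label{eq:spr}
\limsup_{n\to\infty}\frac1n\log e_n<h.
\end{equation}

Suppose not. Then there are vertices $a,b$ and arbitrarily large $n$ with at least $e^{n(h-o(1))}$ edges of length $n$ from $a$ to $b$. Complete them to loops by one fixed route from $b$ to $a$, and concatenate these loops independently and uniformly. This gives ergodic $\sigma$-invariant measures $\hat\nu_n$ with entropy at least $h-o(1)$ and $\hat\nu_n(\Sigma_0)\to0$.

Their projections have the same entropies. By (i), a subsequence of the projections converges to a measure of maximal entropy, so it eventually lies in $\cV$. This contradicts Theorem \ref{thm:main}(4), and proves \eqref{eq:spr}.

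In (M2), the value of $R$ at the last state of an edge depends only on the vertex $a$ at which the edge ends. Call this value $R_a$. Under $\hat\mu$, an edge $e$ from $a$ to $b$ is therefore chosen at $a$ with probability $e^{-h|e|}R_b/R_a$. There are finitely many vertices, so by \eqref{eq:spr} the length of the next edge has a uniform exponential tail. The number of edges traversed before a fixed edge recurs has a geometric tail, because the vertices form a finite irreducible chain. Hence the return time to a fixed state has an exponential moment, and (M3) applies.

Let $\hat\mu_0$ be the normalized restriction of $\hat\mu$ to a cyclic class, and put $\mu_0=\pi_*\hat\mu_0$. It is Bernoulli for $f^p$, by (M1). The functions $\phi\circ\pi$ and $\psi\circ\pi$ are uniformly approximated, with exponentially small error, by functions of the coordinates in $[-pn/3,pn/3]$. For such functions (M3) gives exponentially small correlations at time $pn$.
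\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
Use an adapted metric \cite{Go}. By subadditivity, \eqref{eq:gap} still holds after replacing $N$ by a multiple and decreasing $c$. The cones $\|v^F\|\le\|v^E\|$ and $\|v^E\|\le\|v^F\|$ form a cone pair on $M$. By \eqref{eq:gap}, hypothesis (ii) of Theorem \ref{thm:mixing} holds with $\chi=c/2$.

We verify (i) by a standard expansiveness argument (compare \cite{LVY}). Let $\nu$ be ergodic with $h_\nu(f)>h_0$, and let $x$ be typical for $\nu$. Suppose that $y\ne x$ and $d(f^nx,f^ny)\le\epsilon$ for all $n\in\Z$. Put $w_n=\exp_{f^nx}^{-1}(f^ny)$. For $|j|\le N$ we have $w_{n+j}=Df^jw_n+o(\|w_n\|)$ as $\epsilon\to0$, uniformly in $x$ and $n$.

Assume first that $\|w_0^E\|\le\|w_0^F\|$. If $\epsilon$ is small, independently of $\nu$, then domination preserves this inequality for all $n\ge0$, and
$$\log\|w^F_{n+N}\|-\log\|w^F_n\|\ge\log m(Df^N|_{F(f^nx)})-cN/2.$$
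Sum over $0\le n<k$. The left side stays bounded above. The right side tends to $+\infty$, by \eqref{eq:gap} and Birkhoff's theorem. This is a contradiction. The case $\|w_0^F\|\le\|w_0^E\|$ is treated in the same way with $f^{-1}$.

Therefore every finite partition of diameter less than $\epsilon$ is generating for all such $\nu$. Let ergodic measures $\nu_k$, with entropies tending to $h_{top}(f)$, converge to $\mu$. Choose such a partition $\mathcal Q$ with $\mu$-null boundaries. Then
$$h_\mu(f)\ge h_\mu(f,\mathcal Q)\ge\limsup_kh_{\nu_k}(f,\mathcal Q)=h_{top}(f).$$
This proves (i). Theorems \ref{thm:mixing} and \ref{thm:eq}(4) now apply.

For the last assertion take $h_0=h_{top}(f)/2$. If $E$ is uniformly contracting, the first inequality in \eqref{eq:gap} is clear for large $N$. Let $E$ be quasi-conformal, and let $\nu$ be ergodic with $h_\nu(f)>h_0$. By Ruelle's inequality for $f^{-1}$, the smallest exponent of $\nu$ is at most $-h_0/\dim M$. By domination it occurs in $E$. By superadditivity it is at least $\frac1N\int\log m(Df^N|_E)\,d\nu$. Quasi-conformality then gives
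$$\frac1N\int\log\|Df^N|_E\|\,d\nu\le-\frac{h_0}{2\dim M}$$
for all large $N$, uniformly in $\nu$. The argument for $F$ is symmetric.
\end{proof}

\end{document}
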